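\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\OO}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}
\title{Fisher--Hartwig Asymptotics and Maximal Fluctuation for the Number of Particles in the Airy$_\beta$ Random Point Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\beta>0$ we find the asymptotics of the joint Fourier--Laplace transform of the numbers of particles in several large intervals of the Airy$_\beta$ random point field, with an explicit constant and a power error term. This yields the Central Limit Theorem, the constant terms of all cumulants, and a local limit theorem in the range of large deviations. We also determine the almost sure growth of the maximal deviation of the counting function from its mean. Even for $\beta=2$, only the upper bound was known.
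\end{abstract}

\section{Introduction and Formulation of Results}

The eigenvalues of Gaussian real symmetric, hermitian and quaternion self-dual matrices have a joint density proportional to
\[
\prod_{i<j}|x_i-x_j|^\beta\,\exp\Bigl(-\frac\beta4\sum_i x_i^2\Bigr)
\]
with $\beta=1,2,4$. This density makes sense for all $\beta>0$. Ram\'{\i}rez, Rider and Vir\'ag ([RRV]) proved that its largest particles, suitably rescaled, converge to $-\Lambda_1>-\Lambda_2>\dots$, where $\Lambda_j$ are the eigenvalues of the stochastic Airy operator
\begin{equation}\label{SAO}
H=-\frac{d^2}{dx^2}+x+\frac2{\sqrt\beta}B'(x)
\end{equation}
on $[0,\infty)$ with the Dirichlet condition. Here $B$ is a Brownian motion. The limit is called the Airy$_\beta$ random point field. For $\beta=2$ it is the determinantal field with the Airy kernel. We put
\[
N(\lambda)=\#\{j:\Lambda_j\le\lambda\},\qquad \mu(\lambda)=\tfrac23\lambda_+^{3/2},\qquad X(\lambda)=\pi N(\lambda)-\mu(\lambda).
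\]

Soshnikov ([So], Theorem 1) proved that for $\beta=2$ the counts
\[
\nu_1(T)=N(T),\qquad \nu_j(T)=N(jT)-N((j-1)T),\quad j\ge2,
\]
are jointly asymptotically normal, with variances of order $\log T$. His proof uses the Costin--Lebowitz theorem ([CL]) and therefore the determinantal structure. Our first theorem describes the joint law of these counts for all $\beta$, up to a power of $T$. To state it, let
\[
\kappa=\frac1{2\beta}-\frac14,\qquad
\Sigma_{jj}=\frac1\beta\log\bigl(8\lambda_j^{3/2}\bigr),\qquad
\Sigma_{ij}=\frac1\beta\log\frac{\sqrt{\lambda_i}+\sqrt{\lambda_j}}{|\sqrt{\lambda_i}-\sqrt{\lambda_j}|}\quad(i\ne j),
\]
\begin{equation}\label{Psi}
g_j(v)=\frac{\Gamma(1+\frac{\beta j}2)^2}{\Gamma(1+\frac{\beta j}2+\frac{iv}2)\,\Gamma(1+\frac{\beta j}2-\frac{iv}2)},\qquad
\Psi(v)=\lim_{n\to\infty}n^{-v^2/(2\beta)}\prod_{j=0}^n g_j(v).
\end{equation}
Since $g_j(v)=1+v^2/(2\beta j)+O(j^{-2})$, the function $\Psi$ is entire. It is even, positive on the real line, and $\Psi(0)=1$.

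\begin{theorem}
For every $\beta>0$ there is $c>0$ with the following property. Fix $n\ge1$ and $\eps,A>0$. Let $\lambda_1,\dots,\lambda_n\in[\eps T,T/\eps]$ be at mutual distances at least $\eps T$. Let $v\in\mathbb C^n$ satisfy $|\Re v_j|\le A$ and $|\Im v_j|\le1$, and put $u=\Re v$. Then, uniformly as $T\to\infty$,
\begin{equation}\label{main}
E\exp\Bigl(\sum_{j=1}^n v_jX(\lambda_j)\Bigr)
=e^{\frac12 v\cdot\Sigma v}\prod_{j=1}^n e^{\pi\kappa v_j}\Psi(v_j)+O\bigl(T^{-c}e^{\frac12u\cdot\Sigma u}\bigr),
\end{equation}
where $v\cdot\Sigma v=\sum_{i,j}\Sigma_{ij}v_iv_j$.
\end{theorem}

Since $N$ takes integer values, the range $|\Im v_j|\le 1$ is a full period. For $v$ real or close to real, the error in \eqref{main} is a relative error of power size.

\begin{corollary}
Let $\beta>0$ and $\sigma^2=\beta^{-1}\log(8T^{3/2})$. As $T\to\infty$ the following hold, with some $c>0$.

a) The mean and the variance are
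\begin{equation}\label{meanvar}
EN(T)=\frac2{3\pi}T^{3/2}+\frac1{2\beta}-\frac14+O(T^{-c}),\qquad
\Var N(T)=\frac{\sigma^2+\Psi''(0)}{\pi^2}+O(T^{-c}).
\end{equation}
For $l\ge3$, the $l$th cumulant of $N(T)$ is $\pi^{-l}(\log\Psi)^{(l)}(0)+O(T^{-c})$.

b) The sequence $(\nu_j-E\nu_j)/\sqrt{\Var\nu_j}$, $j\ge1$, converges in distribution to
\[
Z_1,\quad (Z_2-Z_1)/\sqrt2,\quad (Z_3-Z_2)/\sqrt2,\quad\dots,
\]
where $Z_j$ are independent standard normal variables.

c) Uniformly over the integers $l$ such that $x=\pi(l-\kappa)-\mu(T)$ satisfies $|x|\le A\log T$,
\[
P(N(T)=l)=\sqrt{\frac{\pi}{2\sigma^2}}\;e^{-x^2/(2\sigma^2)}\,\Psi\Bigl(\frac{x}{\sigma^2}\Bigr)\Bigl(1+O\Bigl(\frac1{\log T}\Bigr)\Bigr).
\]
\end{corollary}

\begin{remark}
For $\beta=2$ one has $\Psi(v)=G(1+\frac{iv}2)G(1-\frac{iv}2)$, where $G$ is the Barnes function. For real $v$, \eqref{main} is then the formula of Charlier and Claeys ([CC1]). The case $n=1$ was treated earlier by Bothner and Buckingham ([BB]) for the thinned ensembles with $\beta=1,2,4$. Both papers use Riemann--Hilbert problems. In agreement with [CC1], the coefficient of $\log T$ in $\Var\nu_j$ at $\beta=2$ is $3/(4\pi^2)$ for $j=1$ and $3/(2\pi^2)$ for $j\ge2$, and the limiting correlation of $\nu_1,\nu_2$ is $-1/\sqrt2$. The values $11/(12\pi^2)$ and $-1/2$ given in [So] should be corrected accordingly.
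\end{remark}

\begin{remark}
For general $\beta$, Gorin and Zhang ([GZ]) recently proved that smoothed counting functions of the Airy$_\beta$ line ensemble converge to the Gaussian free field. They state the constant $\frac1{2\beta}-\frac14$ and the leading term of the variance in \eqref{meanvar} as expected results, and suggest that the operator \eqref{SAO} should give a proof. Central Limit Theorems for counting functions are known for the circular $\beta$-ensemble ([Ki]), the Sine$_\beta$ field ([KVV]), and finite $\beta$-ensembles up to the edge ([BMP]). Fisher--Hartwig asymptotics for the circular $\beta$-ensemble were conjectured by Forrester and Frankel ([FF]) and recently established by Chhaibi, M\'eliot, Najnudel and Nikeghbali ([CMNN]). On the circle the product in \eqref{Psi} comes directly from the Morris integral. We have no such exact formula at the soft edge, and most of our work goes into showing that the same function appears there.
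\end{remark}

At a given point, $X$ is of order $\sqrt{\log T}$. The next theorem gives the size of its extreme values.

\begin{theorem}
For every $\beta>0$ and either choice of the sign, almost surely
\[
\lim_{T\to\infty}\frac1{\log T}\sup_{0\le\lambda\le T}\pm\Bigl(N(\lambda)-\frac2{3\pi}\lambda^{3/2}\Bigr)=\frac3{\pi\sqrt{2\beta}} .
\]
Consequently,
\[
\limsup_{j\to\infty}\ \pm\frac{\frac2{3\pi}\Lambda_j^{3/2}-j}{\log j}=\frac1\pi\sqrt{\frac2\beta}.
\]
\end{theorem}

\begin{remark}
For $\beta=2$ the upper bound is due to Charlier and Claeys ([CC2]), who note that their method does not give a lower bound. To our knowledge the lower bound is new for every $\beta$. Earlier rigidity estimates for Airy$_\beta$ are in [AB] and [Zh]. Analogues of Theorem 2, with convergence in probability, are known for unitary matrices ([ABB]), the circular $\beta$-ensemble ([CMN], with lower order terms), Sine$_\beta$ ([HP]) and hermitian ensembles ([CFLW]).
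\end{remark}

In \S2 we introduce a Pr\"ufer phase for \eqref{SAO} at real and complex energies. Averaging of such phases is a standard tool (see [Ki], [KVV], and [PP] for the present operator). Theorem 1 and its corollary are proven in \S3. To find the constant we move the energy away from the real axis. Far from the axis the fluctuations are Gaussian, and the independence of spectral weights and eigenvalues ([PP]) lets us carry this information back. Close to the axis we meet a diffusion that Chhaibi and Najnudel ([CN]) found in the circular ensemble, and this produces $\Psi$. Theorem 2 is proven in \S4 by Kistler's multiscale second moment method ([Kis], see also [ABB]).

\section{The Phase of the Stochastic Airy Operator}

We take $B$ to be two-sided and denote by $H_x$ the operator \eqref{SAO} on $[x,\infty)$ with the Dirichlet condition at $x$. After a shift, $H_x-x$ has the law of $H$. Let $\Lambda_j(x)$ be its eigenvalues, $N_x$ their counting function, and $q_j(x)$ the squared derivative at $x$ of the $j$th normalized eigenfunction.

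We use the following facts of Sturm--Liouville theory, which applies to \eqref{SAO} (see [RRV], [Mi]). For $\zeta\in\mathbb C$ the equation $H\psi=\zeta\psi$ has a solution that is square integrable at $+\infty$, unique up to a factor. (It is the stochastic Airy function of [LP].) For real $\zeta=\lambda$ it has $N_x(\lambda)$ zeros in $[x,\infty)$. The Weyl function $m(x,\zeta)=\psi'(x)/\psi(x)$ is meromorphic in $\zeta$ and depends only on the increments of $B$ on $[x,\infty)$. Moreover,
\begin{equation}\label{weyl}
\Im m(x,\zeta)=\sum_j\frac{q_j(x)\Im\zeta}{|\Lambda_j(x)-\zeta|^2},\qquad \frac{d}{dx}\Lambda_j(x)=q_j(x).
\end{equation}

\begin{lemma}\label{apriori}
a) For $A>0$ and $\lambda\le3$ we have $Ee^{AN(\lambda)}\le1+C_Ae^{c\lambda}$.

b) Let $\lambda\in\mathbb R$ and $r\ge1$. With probability at least $1-Ce^{-cr}$, we have $-\infty<m(x,\lambda)\le-1$ for all $x\ge\lambda+r$.
\end{lemma}

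\begin{proof}
Let $b(I)$ be the oscillation of $B$ on a unit interval $I$. Integration by parts and the bound $\sup_If^2\le\int_I(f^2+2|ff'|)$ give
\[
\frac2{\sqrt\beta}\Bigl|\int_If^2dB\Bigr|+\sup_If^2\le\frac12\int_If'^2+C(1+b(I)^2)\int_If^2 .
\]
Put $b_l=b([l,l+1])$. Neumann bracketing yields
\[
N(\lambda)\le\sum_{l\ge0}C(1+b_l)\,1\{C(1+b_l^2)\ge l-\lambda\}.
\]
The $b_l$ are independent and have Gaussian tails, which proves a).

In b) we may take $\lambda=0$. With the stated probability, $C(1+b(I)^2)\le\inf I$ for all unit intervals $I\subset[r,\infty)$. For $x\ge r$ the quadratic form of \eqref{SAO} on $[x,\infty)$, with no boundary condition, is then at least $f(x)^2+\frac12\int f'^2$. We apply this to $\psi$ times a cutoff and remove the cutoff. The result is $-\psi(x)\psi'(x)\ge\psi(x)^2+\frac12\int_x^\infty\psi'^2$, which gives b).
\end{proof}

We extend $X$ to the upper half-plane by the Poisson integral
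\begin{equation}\label{poisson}
X(\lambda+i\eta)=\int P_\eta(\tau)X(\lambda+\tau)\,d\tau,\qquad P_\eta(\tau)=\frac{\eta}{\pi(\tau^2+\eta^2)} .
\end{equation}
It converges by Lemma \ref{apriori} and the estimate \eqref{real} below, whose proof uses only $\eta=0$.

Fix $\zeta=\lambda+i\eta$ with $\eta\ge0$, and run the time $t=\lambda-x$ from right to left. We allow all real $t$ if $\eta>0$, and $t\ge1$ if $\eta=0$. Put $W(t)=B(\lambda-t)$, let $\F_t$ be generated by the increments of $W$ up to time $t$, and define
\[
k=\sqrt{t+i\eta},\qquad m=m(\lambda-t,\zeta),\qquad w=\frac{ik-m}{ik+m},\qquad\rho=|w|^2,
\]
with $k$ in the first quadrant. Since $1+w=2ik/(ik+m)$ and $\Im m\ge0$,
\begin{equation}\label{wbound}
|w|\le1+2|k|/\Re k .
\end{equation}
In particular $|w|\le4$ for $t\ge0$. If $\eta=0$, then $|w|=1$.

Let $h(t)=\pi N_{\lambda-t}(\lambda)-\mu(t)$ if $\eta=0$, and
\[
h(t)=\int P_\eta(\tau)\bigl(\pi N_{\lambda-t}(\lambda+\tau)-\mu(t+\tau)\bigr)d\tau\quad\text{if }\eta>0 .
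\]
The law of the process $(h,m)$ does not depend on $\lambda$, and $h(\lambda)=X(\zeta)$. We define the phase by
\[
\theta(t)=h(t)+\arg(1+w(t)),
\]
with the principal value of the argument. For $\eta>0$ both terms are continuous. For $\eta=0$ their jumps cancel (we set $\arg 0=-\pi/2$), and $\arg(1+w)$ equals $\theta+\mu(t)$ reduced modulo $\pi$ to $[-\pi/2,\pi/2)$.

The Riccati equation reads $dm=(m^2+k^2)dt+2\beta^{-1/2}dW$. By It\^o's formula,
\begin{align}
dw&=\Bigl[2ikw+\frac1{k^2}\Bigl(\frac{1-w^2}4-\frac{(1+w)^3}\beta\Bigr)\Bigr]dt+\frac{i(1+w)^2}{\sqrt\beta\,k}\,dW,\label{dw}\\
d\theta&=\Im\Bigl[\frac1{k^2}\Bigl(\frac{1-w}4-\frac{(1+w)^2}{2\beta}\Bigr)\Bigr]dt+\frac1{\sqrt\beta}\Re\frac{1+w}k\,dW.\label{dtheta}
\end{align}
To obtain \eqref{dtheta}, note that $dh=(\Im m-\Re k)dt$ by \eqref{weyl}. This cancels the imaginary part of the term $2ikw/(1+w)=ik-m$ in $d\log(1+w)$. For $\eta=0$ one uses the coordinate $-1/m$ near the poles of $m$. We also record the consequence of \eqref{dw} that, as long as $|w|\le L$ with $L\ge 1$,
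\begin{equation}\label{moments}
\frac d{dt}E\rho^l\le-4l\,\Im k\;E\rho^l+C_lL^4|k|^{-2}E\rho^{l-1},\qquad l=1,2,\dots
\end{equation}

We write $\xi=\OO(a)$ if $E\exp(|\xi|^2/(Ca)^2)\le2$. This is a bound on a norm, so such estimates can be added. A stochastic integral whose bracket is at most $a^2$ is $\OO(a)$. For a starting time $t_0$ we put $k_0=\min_{t\ge t_0}|k(t)|$.

\begin{lemma}\label{average}
Let $dY=(i\omega Y+b_1)dt+b_2\,dW$ on $[t_0,t_1]$, where $|Y|+|k|^2|b_1|+|k||b_2|\le C$. Let $f,\omega$ be deterministic complex functions such that $g=f/\omega$ satisfies $|g|+|k|^2|g'|\le a|k|^{-\alpha}$, with $\alpha=1$ or $3$. Then
\[
\int_{t_0}^{t_1}fY\,dt=\OO(ak_0^{-\alpha}).
\]
The same bound holds conditionally on $\F_s$ for any $s\le t_0$.
\end{lemma}

\begin{proof}
Integrate the identity $ifY\,dt=d(gY)-(g'Y+gb_1)dt-gb_2\,dW$, and use $\int_{t_0}^\infty|k|^{-2-\gamma}dt\le Ck_0^{-\gamma}$ for $\gamma=\alpha$ and $\gamma=2\alpha$.
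\end{proof}

For $Y=w^j\bar w^l$ we have $\omega=2(jk-l\bar k)$. If $j\ne l$, then $|\omega|\ge2|k|$. If $j=l=1$, then $|\omega|=4\Im k\ge2\eta/|k|$. In both cases $|\omega'/\omega|\le C|k|^{-2}$. Hence, if $w$ is bounded and $|f|+|k|^2|f'|\le C|k|^{-2}$,
\begin{equation}\label{osc}
\int_{t_0}^{t_1}fw^j\bar w^l\,dt=\OO(k_0^{-3})\quad(j\ne l),\qquad\int_{t_0}^{t_1}f\rho\,dt=\OO\Bigl(\frac1{\eta k_0}\Bigr).
\end{equation}
If we only know that $|w|\le L$, these bounds hold for $j+l\le2$ with an extra factor $L^4$.

Next, let $w$ and $w_*$ correspond to real energies $\lambda$ and $\lambda+d$, $d>0$. We evaluate them at the same point $x=\lambda-t$. Then
\begin{equation}\label{cross}
\int_{t_0}^{t_1}\frac{Y\,dt}{\sqrt{t(t+d)}}=\OO\Bigl(t_0^{-3/2}+\frac1{d\sqrt{t_0}}\Bigr),\qquad Y=w,\ w_*,\ ww_*,\ \bar ww_* .
\end{equation}
Indeed, in the first three cases $\omega\ge2\sqrt t$. In the last one $\omega=2\sqrt{t+d}-2\sqrt t$, so that $g=(t^{-1/2}+(t+d)^{-1/2})/(2d)$.

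Let $v$ be real and $Ee^{v\theta(t_0)}<\infty$. We define a measure $Q$ on paths as follows. On $\F_{t_0}$ it has density proportional to $e^{v\theta(t_0)}$. After time $t_0$, the process $W$ has the drift $v\beta^{-1/2}\Re((1+w)/k)$. This adds $O(L^3|k|^{-2})$ to the drift in \eqref{dw}, so \eqref{osc} also holds under $Q$. Put
\[
p=\frac{v^2}{2\beta},\qquad G_v(t)=e^{-\kappa v\arg(t+i\eta)}\,(|k|\Re k)^p .
\]

\begin{lemma}\label{girsanov}
If $|w|\le L$ on $[t_0,t]$, then
\begin{equation}\label{FK}
\frac{Ee^{v\theta(t)}}{G_v(t)}=\frac{Ee^{v\theta(t_0)}}{G_v(t_0)}\;E^Q\exp\Bigl(\frac p2\int_{t_0}^t\frac{\rho}{|k|^2}+\OO(L^4k_0^{-3})\Bigr).
\end{equation}
\end{lemma}

\begin{proof}
By Girsanov's theorem, $Ee^{v\theta(t)}/Ee^{v\theta(t_0)}=E^Q\exp\int_{t_0}^t\Xi$, where $\Xi$ is $v$ times the drift in \eqref{dtheta} plus $p(\Re\frac{1+w}k)^2$. Up to terms linear in $w,w^2,\bar w,\bar w^2$, which are covered by \eqref{osc}, $\Xi$ equals
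\[
-\kappa v\Im k^{-2}+p(\Re k^{-1})^2+\frac{p\rho}{2|k|^2}.
\]
The first two terms add up to $(\log G_v)'$.
\end{proof}

For $\eta=0$ we have $\rho=1$ and $G_v=t^p$, and $\theta(1)$ has all exponential moments by Lemma \ref{apriori}. So there is $\Theta(v)>0$ such that, locally uniformly in real $v$ and for $t\ge t_0\ge1$,
\begin{equation}\label{real}
Ee^{v\theta(t)}=\Theta(v)\,t^{3v^2/(4\beta)}e^{O(t^{-3/2})},\qquad Ee^{v(\theta(t)-\theta(t_0))}\le C(t/t_0)^{3v^2/(4\beta)} .
\end{equation}
The second bound is the same computation without the weight $e^{v\theta(t_0)}$. Also, by \eqref{dtheta} and \eqref{osc},
\begin{equation}\label{mart}
\theta(t)-\theta(t_0)=\int_{t_0}^t\frac{1+\Re w(s)}{\sqrt{\beta s}}\,dW(s)+\OO(t_0^{-3/2}),
\end{equation}
and the bracket of this integral is $\frac3{2\beta}\log(t/t_0)+\OO(t_0^{-3/2})$.

We call an event negligible if its probability is $O(T^{-A})$ for every $A$. By the Cauchy--Schwarz inequality, such events can be discarded in expectations of variables whose second moments are bounded by a power of $T$.

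\begin{lemma}\label{gauss}
Let $M$ be a vector of fixed dimension whose entries are stochastic integrals over a finite time interval, with bounded adapted integrands that vanish on a deterministic set of times $I$. Suppose that $\langle M\rangle=V+\OO(T^{-4a})$, where $V\ge0$ is a deterministic matrix and $a>0$. Then, on an extended probability space, there is a centered Gaussian vector $Z$ with covariance $V+T^{-3a}\mathrm{Id}$, independent of the increments of $W$ on $I$, such that $|M-Z|\le T^{-a}$ outside a negligible event.
\end{lemma}

\begin{proof}
Put $V'=V+T^{-3a}\mathrm{Id}$. Let $\tau$ be the first time at which $V'-\langle M\rangle_t$ is singular, or the terminal time if there is none. Set
\[
Z=M_\tau+(V'-\langle M\rangle_\tau)^{1/2}Z_0,
\]
where $Z_0$ is an independent standard Gaussian vector. Outside a negligible event $\|\langle M\rangle-V\|<T^{-3a}$. Then $\tau$ is the terminal time and $|M-Z|\le2T^{-3a/2}|Z_0|$, which gives the last claim.

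If $f\in L^2(I)$ is deterministic and real, then $\int f\,dW$ is orthogonal to $M$. So for real $z$
\[
Ee^{iz\cdot Z+i\int fdW}=e^{-\frac12z\cdot V'z}\,Ee^{iz\cdot M_\tau+\frac12z\cdot\langle M\rangle_\tau z+i\int fdW}=e^{-\frac12z\cdot V'z-\frac12\int f^2}.\qedhere
\]
\end{proof}

\section{Proof of Theorem 1}

The central point is the evaluation of the constant in \eqref{real}.

\begin{proposition}\label{constant}
For all sufficiently small real $v$,
\begin{equation}\label{Theta}
g_0(v)\,\Theta(v)=e^{\pi\kappa v}\,8^{v^2/(2\beta)}\,\Psi(v).
\end{equation}
\end{proposition}

We first deduce Theorem 1 from the proposition. In this part $\eta=0$ and $u=\Re v$ is bounded. The exponents $c$ and $\delta$ depend only on $\beta$.

\begin{lemma}\label{strip}
The function $\Theta$ extends analytically to a strip $|\Im v|<\delta$, in which
\[
Ee^{v\theta(t)}=t^{3v^2/(4\beta)}\bigl(\Theta(v)+O(t^{-c})\bigr).
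\]
\end{lemma}

\begin{proof}
Let $r\le t\le r^2$. We apply Lemma \ref{gauss} to \eqref{mart} with $T=t_0=r$. Outside a negligible event $\theta(t)=\theta(r)+Z+O(r^{-c})$, where $Z$ is independent of $\F_r$ and has variance $\frac3{2\beta}\log(t/r)+O(r^{-c})$. By \eqref{real},
\[
Ee^{v\theta(t)}=(t/r)^{3v^2/(4\beta)}Ee^{v\theta(r)}+O\bigl(r^{-c}t^{3u^2/(4\beta)}\bigr).
\]
If $\delta$ is small, the entire function $t^{-3v^2/(4\beta)}Ee^{v\theta(t)}$ therefore varies by $O(r^{-c/2})$ in the strip as $t$ runs over $[r,r^2]$. It remains to sum along $r,r^2,r^4,\dots$
\end{proof}

The non-Gaussian part of the phase is created near the turning point $x=\lambda$. The next lemma shows that distant turning points contribute independently.

\begin{lemma}\label{local}
For large $r$ there is a random variable $\xi$, depending only on the increments of $B$ on $[\lambda-r,\lambda+r^3]$, such that
\[
P\bigl(|\xi-\theta(r)|>e^{-r}\bigr)\le Ce^{-cr},\qquad Ee^{u\xi}\le Cr^{3u^2/(4\beta)} .
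\]
\end{lemma}

\begin{proof}
For all real $t$, define a continuous angle $\varphi(t)$ by $m=-\cot\varphi$ and $\lfloor\varphi/\pi\rfloor=N_{\lambda-t}(\lambda)$. It solves
\[
d\varphi=\Bigl(\cos^2\varphi+t\sin^2\varphi+\frac4\beta\sin^3\varphi\cos\varphi\Bigr)dt+\frac2{\sqrt\beta}\sin^2\varphi\,dW .
\]
The phase $\theta(r)=\pi\lfloor\varphi/\pi\rfloor-\arctan(r^{-1/2}\cot\varphi)-\mu(r)$ is a $\sqrt r$-Lipschitz function of $\varphi=\varphi(r)$. Let $\tilde\varphi$ solve the same equation with $\tilde\varphi(-r^3)=0$. Let $\tilde m,\tilde\theta$ correspond to it, and put $\xi=\tilde\theta(r)$. Since $0\le\tilde\varphi\le\varphi$, the exponential moments of $\tilde\theta(1)$ are bounded. After $t=1$ the process $\tilde\theta$ obeys \eqref{dtheta}, so Lemma \ref{girsanov} gives the bound on $Ee^{u\xi}$.

Let $\mathcal A\in\F_{-r}$ be the event of Lemma \ref{apriori} b). On $\mathcal A$ we have $\tilde m<m\le-1$ for $-r^3<t\le-r$. The difference $\Delta=m-\tilde m$ satisfies
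\[
\Delta'=(2m-\Delta)\Delta\le-2\Delta-\Delta^2 .
\]
Hence $\Delta(1-r^3)\le1$ and $|\varphi(-r)-\tilde\varphi(-r)|\le\Delta(-r)\le e^{-r^3}$. On $[-r,r]$ the drift of $\varphi$ is $Cr$-Lipschitz and its diffusion coefficient is $C$-Lipschitz. Gronwall's inequality gives $E[|\varphi(r)-\tilde\varphi(r)|^2;\mathcal A]\le e^{Cr^2-2r^3}$, and the lemma follows.
\end{proof}

Now let $\lambda_1,\dots,\lambda_n$ be as in Theorem 1, and let $\theta_j$ be the phase at the energy $\lambda_j$ and the point $x=0$. Take $r=T^{1/4}$. The intervals $[\lambda_j-r,\lambda_j+r^3]$ are disjoint for large $T$, so the corresponding variables $\xi_j$ of Lemma \ref{local} are independent. Let $I$ be the union of these intervals.

Let $M_j$ be the stochastic integral in \eqref{mart} for the energy $\lambda_j$, taken over $r\le t\le\lambda_j$, with the points $x\in I$ removed. The removed part has bracket $O(r^3/T)=O(T^{-1/4})$. For $d=\lambda_i-\lambda_j>0$ we have
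\[
\frac1\beta\int_0^{\lambda_j}\frac{dt}{\sqrt{t(t+d)}}=\Sigma_{ij}.
\]
So \eqref{osc} and \eqref{cross} give $\langle M\rangle=V+\OO(T^{-1/4})$, where $V_{jj}=\frac3{2\beta}\log(\lambda_j/r)$ and $V_{ij}=\Sigma_{ij}$ for $i\neq j$. The least eigenvalue of $V$ is at least $c\log T$. By Lemmas \ref{gauss} and \ref{local}, outside a negligible event
\begin{equation}\label{coupling}
\theta_j=\xi_j+Z_j+O(T^{-c}),\qquad j=1,\dots,n,
\end{equation}
where $Z$ is centered Gaussian with covariance $V+O(T^{-c})$ and is independent of $\xi$.

Let $\chi_v$ be the $\pi$-periodic function equal to $e^{-vs}$ for $-\pi/2\le s<\pi/2$. Its mean is $\sinh(\pi v/2)/(\pi v/2)=g_0(v)$. The left side of \eqref{main} is $EF(\theta_1,\dots,\theta_n)$, where
\[
F(z)=e^{v\cdot z}\prod_j\chi_{v_j}(z_j+\mu(\lambda_j)) .
\]
The function $F$ is piecewise constant and $|F(z)|\le Ce^{u\cdot z}$. When \eqref{coupling} holds, $F(\theta)=F(\xi+Z)$ unless a coordinate of $\xi+Z$ is within $O(T^{-c})$ of a jump. Under the weight $e^{u\cdot(\xi+Z)}$ this has probability $O(T^{-c})$, because the weight only shifts the mean of $Z$. Also $Ee^{u\cdot(\xi+Z)}\le Ce^{\frac12u\cdot\Sigma u}$. So we may replace $\theta$ by $\xi+Z$, within the error allowed in \eqref{main}.

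We now expand the functions $\chi_{v_j}$ in Fourier series. The term with index $l\in\mathbb Z^n$ is bounded by
\[
C\bigl|Ee^{(v+2il)\cdot(\xi+Z)}\bigr|\le Ce^{\frac12u\cdot\Sigma u}\,T^{-c|\Im v+2l|^2}.
\]
Since $|\Im v_j+2l_j|\ge|l_j|$, the sum over $l\ne0$ is absorbed by the error. If $|\Im v_j|\ge\delta$ for some $j$, so are the term $l=0$ and the main term of \eqref{main}. Otherwise Lemmas \ref{strip} and \ref{local} show that, within the same error, the term $l=0$ equals
\[
e^{\frac12v\cdot Vv}\prod_jg_0(v_j)\,\Theta(v_j)\,r^{3v_j^2/(4\beta)}.
\]
By analytic continuation \eqref{Theta} holds in the whole strip. This gives \eqref{main}.

\medskip

We turn to the proof of Proposition \ref{constant}. From now on $\eta>0$, and $v$ is real with $0<p\le1/240$. By \eqref{real}, $Ee^{4|vX(\lambda)|}\le C(1+|\lambda|)^{1/10}$ for real $\lambda$. Jensen's inequality in \eqref{poisson} then gives
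\begin{equation}\label{jensen}
Ee^{4|vX(t+i\eta)|}+Ee^{4|v\theta(t)|}\le C(1+|t|+\eta)^{1/10}.
\end{equation}

\begin{lemma}\label{far}
The limit $D(\eta)=\lim_{t\to\infty}t^{-p}Ee^{v\theta(t)}$ exists, locally uniformly in $\eta>0$, and
\[
\lim_{\eta\to\infty}\eta^pD(\eta)=2^pe^{\pi\kappa v}.
\]
\end{lemma}

\begin{proof}
By \eqref{osc}, the whole exponent in \eqref{FK} is $\OO(L^4(k_0^{-3}+\eta^{-1}k_0^{-1}))$, uniformly in $t$. This tends to zero as $t_0\to\infty$. Since $G_v(t)\sim t^p$, the limit exists.

For large $\eta$ take $t_0=-\eta^{5/4}$. Since $\Re k\ge\eta/(2|k|)$, the bound \eqref{wbound} allows $L=C\eta^{1/4}$ on $[t_0-1,\infty)$. Also $k_0=\sqrt\eta$. So the exponent in \eqref{FK} is $\OO(\eta^{-1/2})$, and
\[
D(\eta)\sim Ee^{v\theta(t_0)}/G_v(t_0).
\]
At $t_0$ we have $|k|\Re k=\eta|k|/(2\Im k)\sim\eta/2$, so that $G_v(t_0)\sim e^{-\pi\kappa v}(\eta/2)^p$.

It remains to show that $Ee^{v\theta(t_0)}\to1$. By Jensen's inequality and Lemma \ref{apriori} a),
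\[
Ee^{4|vX(t_0+i\eta)|}-1\le Ce^{-c|t_0|}+C\eta\int_{t_0/2}^\infty\frac{(1+|\tau|)^{1/10}}{(\tau-t_0)^2}\,d\tau\le C\eta^{-1/8}.
\]
Inequality \eqref{moments} on $[t_0-1,t_0]$, where $\Im k\ge\sqrt{\eta/2}$, gives $E\rho(t_0)\le C\eta^{-1/2}$. So the bounded term $\arg(1+w(t_0))$ also tends to zero in probability.
\end{proof}

To compare different values of $\eta$ we use a result of Painchaud and Paquette ([PP], Proposition D.1 and Remark 1.5; see also [GH]). {\it The weights $q_j=q_j(0)$ are independent Gamma variables with mean $1$ and variance $2/\beta$, and they are independent of the spectrum $(\Lambda_j)$.} (The rescaled operator of [PP] has the weights $2q_j$.) Put
\[
S(\zeta)=\frac1\pi\int\frac{X(\tau)\,d\tau}{(\tau-\zeta)^2}.
\]
Then $\partial_\eta X(\lambda+i\eta)=\Re S(\lambda+i\eta)$ and $\|S(\zeta)\|_2\le C\eta^{-1}(1+|\zeta|)^{1/10}$.

\begin{lemma}\label{weights}
For $\Im\zeta=\eta>0$,
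\[
m(0,\zeta)=i\sqrt\zeta+S(\zeta)+R(\zeta),\qquad R(\zeta)=\sum_j\frac{q_j-1}{\Lambda_j-\zeta}.
\]
Given the spectrum, $R$ has mean zero, and $E|R|^2=\frac2{\beta\eta}(\Re\sqrt\zeta+E\Im S)$.
\end{lemma}

\begin{proof}
Integration by parts gives $\Im S=\sum_j\eta|\Lambda_j-\zeta|^{-2}-\Re\sqrt\zeta$. So the series $R$ converges almost surely and in $L^2$, and has the stated moments. It is analytic in $\zeta$, because the series for $R(\zeta)-R(i)$ converges absolutely and locally uniformly. By \eqref{weyl}, the analytic function $m-i\sqrt\zeta-S-R$ is real. Hence it is a random constant.

Let $\zeta=i\eta$ with $\eta\to\infty$. Then $S$ and $R$ tend to zero in $L^2$. Inequality \eqref{moments} on $[-1,0]$ gives $E|kw|^2\le C\eta^{-1/2}$ at $t=0$. So $m-ik=-2ikw/(1+w)$ tends to zero in probability, and the constant vanishes.
\end{proof}

\begin{lemma}\label{flat}
The product $\eta^pD(\eta)$ does not depend on $\eta$.
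\end{lemma}

\begin{proof}
All estimates below are uniform for $\eta$ in a compact subset of $(0,\infty)$. Since $\Im k\sim\eta/(2\sqrt t)$, induction in \eqref{moments} gives $E\rho^l\le C_lt^{-l/2}$ for $t\ge1$. Together with \eqref{jensen}, this shows that as $t\to\infty$
\begin{equation}\label{small}
E\bigl[e^{v\theta}(|w|+|k||w|^3)\bigr]=o(1).
\end{equation}
Write $[Y]=E[e^{v\theta(t)}Y(t)]$. In particular $Ee^{vX(t+i\eta)}=[1]+o(1)$.

The variable $X(t+i\eta)$ is a function of the spectrum. So Lemma \ref{weights} gives
\[
\partial_\eta Ee^{vX(t+i\eta)}=vE[e^{vX}\Re S]=vE[e^{vX}\Re(m-ik)]
=2v\Bigl[e^{-v\arg(1+w)}\Im\frac{kw}{1+w}\Bigr].
\]
The probability that $|w|>1/2$ decays faster than any power of $t$, while $\|m-ik\|_2$ grows at most polynomially by Lemma \ref{weights}. We may therefore expand in $w$. By \eqref{small},
\begin{equation}\label{deta}
\partial_\eta Ee^{vX(t+i\eta)}=2v\Im\Bigl(k[w]+\Bigl(\frac{iv}2-1\Bigr)k[w^2]\Bigr)-v^2\Re k\,[\rho]+o(1).
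\end{equation}
On the other hand, \eqref{dw}, \eqref{dtheta} and \eqref{small} give
\[
\frac d{dt}[w^l]=2ilk[w^l]+O(t^{p-1})\quad(l=1,2),\qquad
\frac d{dt}[\rho]=-4\Im k\,[\rho]+\frac{[1]+o(1)}{\beta t}.
\]
We have $[w^l]=o(1)$, $[\rho]=o(1)$ and $\Re k/t=(2/\eta)\Im k\,(1+O(t^{-2}))$. Hence
\[
\int_T^{2T}k[w^l]\frac{dt}t=o(1),\qquad\int_T^{2T}\Re k\,[\rho]\frac{dt}t=\frac1{2\beta\eta}\int_T^{2T}[1]\frac{dt}t+o(1).
\]
We integrate \eqref{deta} against $d\eta\,dt/t$ over $[\eta_1,\eta_2]\times[T,2T]$, divide by $\int_T^{2T}t^{p-1}dt$, and let $T\to\infty$. The result is
\[
D(\eta_2)-D(\eta_1)=-p\int_{\eta_1}^{\eta_2}D(\eta)\frac{d\eta}\eta .\qedhere
\]
\end{proof}

When $\eta$ is small, $\rho$ passes from $1$ to $0$ at times of order $\eta^{-2}$. This passage is governed by the equation
\begin{equation}\label{limit}
d\varrho=\Bigl(-\varrho+\frac{2(1-\varrho)^2}{\beta s}\Bigr)ds+(1-\varrho)\sqrt{\frac{4\varrho}{\beta s}}\;db,\qquad s>0,
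\end{equation}
where $b$ is a Brownian motion, subject to $0\le\varrho\le1$ and $E(1-\varrho_s)\le Cs$. These conditions determine the law of $\varrho$. Indeed, the Yamada--Watanabe theorem applies on $[s_0,\infty)$, so two solutions can be driven there by the same noise. The drift is decreasing in $\varrho$, so the expected distance between them does not increase. It is thus at most $Cs_0$, and $s_0$ is arbitrary. Existence follows from the next proof. Put
\[
J=\int_0^\infty(\varrho_s-1_{s\le1})\frac{ds}s,\qquad K=Ee^{pJ}.
\]

\begin{lemma}\label{near}
$\lim_{\eta\to0}\eta^pD(\eta)=4^{-p}\,\Theta(v)\,K$.
\end{lemma}

\begin{proof}
Fix $t_0\ge2$ which almost surely is not an eigenvalue of $H$. This excludes at most countably many values. Let $Q$ be the measure of Lemma \ref{girsanov}, and put $y=1-\rho$ and $s=4\eta\sqrt t$. For $t\ge1$ and $\eta\le1$ we have $k=\sqrt t\,(1+O(\eta/t))$, and \eqref{dw} gives
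\begin{equation}\label{drho}
d\rho=\Bigl(-4\rho\Im k+\frac{y^2}{\beta t}+\frac{yU}t+O(\eta t^{-2})\Bigr)dt+\Bigl(\frac{2y\Im w}{\sqrt{\beta t}}+O(\eta t^{-3/2})\Bigr)dW,
\end{equation}
where $U=(\frac12+\frac2\beta)\Re w+\frac2\beta\Re w^2$. Under $Q$ the same equation holds with a new Brownian motion and with $\frac v\beta\Im(2w+w^2)$ added to $U$.

We first show that
\begin{equation}\label{entrance}
E^Q|y(t)|\le C(s+\eta^c),\qquad t\ge t_0 .
\end{equation}
The formula $y=4(\Re k\Im m-\Im k\Re m)/|ik+m|^2$ shows that for $t\ge1$
\[
-C\eta\le y\le C(\min(1,\Im m)+\eta).
\]
By \eqref{weyl},
\[
E\int_1^2\min(1,\Im m(0,t+i\eta))\,dt\le CE\sum_{0\le\Lambda_j\le3}\sqrt{q_j\eta}+CE\sum_j\frac{q_j\eta}{1+\Lambda_j^2}\le C\sqrt\eta .
\]
So $Ey^2\le C\sqrt\eta$ at some time in $[1,2]$. Under either measure, \eqref{drho} gives $\frac d{dt}Ey^2\le Ct^{-1}Ey^2+C\eta$. The density of $Q$ on $\F_{t_0}$ is bounded in $L^2$ by \eqref{jensen}. Hence $E^Qy(t)^2\le C\eta^{1/4}t^C$. This proves \eqref{entrance} up to the time $t_1=\eta^{-a}$, if $a>0$ is small. For $t>t_1$ we integrate \eqref{drho}, drop the term $y^2/(\beta t)$, and apply \eqref{osc} to $yU/t$. We obtain
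\[
E^Qy(t)\le E^Qy(t_1)+C(s+t_1^{-3/2}+\eta).
\]
Since $y\ge-C\eta$, \eqref{entrance} follows.

We now pass to the time $s$, in which $dt/t=2ds/s$ and $4\Im k\,dt=(1+O(\eta))ds$. On compact subsets of $(0,\infty)$ the coefficients of \eqref{drho} are bounded, so the laws of $\rho$ under $Q$ are tight as $\eta\to0$. Apply It\^o's formula to a polynomial in $\rho$. By \eqref{osc}, the monomials $w^j\bar w^l$ with $j\ne l$ in the drift contribute $\OO(\eta^3)$. As $2(\Im w)^2=\rho-\Re w^2$, the remaining terms give the generator of \eqref{limit}. Thus every limit point solves \eqref{limit}, and \eqref{entrance} shows that $\rho$ converges in law to $\varrho$.

Let $s_0=4\eta\sqrt{t_0}$ and $J_\eta=\int_{s_0}^\infty(\rho-1_{s\le1})ds/s$. By \eqref{entrance}, the part $s<s_1$ of this integral has $L^1$ norm at most $Cs_1+o(1)$. By \eqref{osc}, the part $s>s_2\ge1$ is $\OO(1/s_2)$. Hence $J_\eta$ converges in law to $J$. Moreover $J_\eta\le C+\OO(1)$, so $E^Qe^{2pJ_\eta}$ is bounded uniformly in $t_0$ and small $\eta$. In particular $E^Qe^{pJ_\eta}\to K$.

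Finally, $\frac12\int_{t_0}^\infty\rho|k|^{-2}dt=J_\eta-\log s_0+O(\eta^2)$. So \eqref{FK} with $t\to\infty$ gives
\[
\eta^pD(\eta)=\frac{Ee^{v\theta(t_0)}}{G_v(t_0)}\,(4\sqrt{t_0})^{-p}\bigl(K+o(1)+O(t_0^{-3/2})\bigr).
\]
As $\eta\to0$, we have $G_v(t_0)\to t_0^p$, and $\theta(t_0)$ converges almost surely to its value at $\eta=0$. The expectation converges too, by \eqref{jensen}. We then let $t_0\to\infty$ and use \eqref{real}.
\end{proof}

We compute $K$ from the circular ensemble. Let $\Phi_j,\Phi_j^*$ be the orthogonal polynomials on the unit circle, and their reversals, whose Verblunsky coefficients $\alpha_j$, $j\ge0$, are independent and rotation invariant, with $|\alpha_j|^2$ of law $\mathrm{Beta}(1,\beta(j+1)/2)$. We use the following fact ([CMN]; [CN], \S3). {\it For $0<r<1$, $\Im\log\Phi_n^*(r)$ converges almost surely to a centered Gaussian variable of variance $-\beta^{-1}\log(1-r^2)$.} The limit \eqref{limit} for the chain below is due to [CN], \S6. We need it under a change of measure, and so we include a proof.

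\begin{lemma}\label{circle}
$K=g_0(v)/\Psi(v)$.
\end{lemma}

\begin{proof}
Put $\eps=1-r^2$, $\rho_j=|r\Phi_{j-1}(r)/\Phi^*_{j-1}(r)|^2$ and $y_j=1-\rho_j$. By the Szeg\H{o} recursion and rotation invariance, $y_1=\eps$ and
\begin{equation}\label{chain}
y_{j+1}=\eps+r^2y_j\frac{1-|\gamma_j|^2}{|1-\gamma_j\sqrt{\rho_j}|^2},\qquad
\Im\log\Phi_n^*(r)=\sum_{j=1}^n\arg(1-\gamma_j\sqrt{\rho_j}),
\end{equation}
where the $\gamma_j$ are independent and $\gamma_j$ has the law of $\alpha_{j-1}$. We have $E|\gamma_j|^2=2/(\beta j)+O(j^{-2})$ and $E|\gamma_j|^3=O(j^{-3/2})$. Therefore
\[
f_j(\rho):=Ee^{v\arg(1-\gamma_j\sqrt\rho)}=\exp\bigl(p\rho/j+e_j(\rho)\bigr),
\]
where $e_j$ is continuous and is $O(j^{-3/2})$ uniformly on $[0,1]$. By symmetry $f_j\ge1$. The binomial series and Gauss's summation formula give
\[
f_j(1)={}_2F_1\bigl(\tfrac{iv}2,-\tfrac{iv}2;1+\tfrac{\beta j}2;1\bigr)=g_j(v).
\]
Let $Q$ now be the measure under which the conditional law of each $\gamma_j$ is weighted by $e^{v\arg(1-\gamma_j\sqrt{\rho_j})}/f_j(\rho_j)$. Then
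\begin{equation}\label{product}
Ee^{v\Im\log\Phi_n^*(r)}=E^Q\prod_{j=1}^nf_j(\rho_j).
\end{equation}

The recursion for $y_j$ is unchanged by $\gamma_j\mapsto\bar\gamma_j$. So in studying it we may replace the weight by $\cosh(v\arg(1-\gamma_j\sqrt{\rho_j}))/f_j(\rho_j)$. This is $1+O(|\gamma_j|^2+1/j)$, and it is at most $1+C|\gamma_j|^2$. The increment $\Delta_j=r^{-2}\rho_{j+1}-\rho_j$ equals
\[
y_j\bigl(-2\sqrt{\rho_j}\Re\gamma_j+(1+\rho_j)|\gamma_j|^2-4\rho_j(\Re\gamma_j)^2\bigr)+O(|\gamma_j|^3).
\]
Its conditional moments given the past are thus
\begin{equation}\label{steps}
E^Q_j\Delta_j=\frac{2y_j^2}{\beta j}+O(j^{-3/2}),\quad E^Q_j\Delta_j^2=\frac{4\rho_jy_j^2}{\beta j}+O(j^{-3/2}),\quad E^Q_j|\Delta_j|^3=O(j^{-3/2}).
\end{equation}
The angular average of the fraction in \eqref{chain} is at most $1$. Hence $E^Qy_{j+1}\le\eps+(1+C/j)E^Qy_j$, and $E^Qy_j\le C\eps j^C$. By \eqref{steps} we also have $E^Qy_{j+1}\le E^Qy_j+\eps+Cj^{-3/2}$. We use the first bound up to $j=\eps^{-a}$, with $a$ small, and the second one afterwards. This gives
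\begin{equation}\label{entrance2}
E^Qy_j\le\eps j+C\eps^c .
\end{equation}
By \eqref{steps}, the processes $\rho_{\lceil s/\eps\rceil}$ are tight on compact subsets of $(0,\infty)$ as $\eps\to0$, and their limit points solve \eqref{limit}. By \eqref{entrance2} they converge in law to $\varrho$.

Next, \eqref{steps} implies $\eps\rho_j\le\rho_j-E^Q_j\rho_{j+1}+C/j$. Dividing by $j$ and summing, we obtain
\begin{equation}\label{tail}
E^Q_l\sum_{j\ge l}\frac{\rho_j}j\le\frac C{\eps l}\qquad\text{for all }l .
\end{equation}
By successive conditioning, the $n$th moment of this sum is at most $n!\,(C/(\eps l))^n$. It follows from \eqref{entrance2} and \eqref{tail} that $J'_\eps=\sum_j(\rho_j-1_{\eps j\le1})/j$ converges in law to $J$. Taking $l$ to be a large multiple of $1/\eps$, we also see that $E^Qe^{AJ'_\eps}$ is bounded for every fixed $A>0$.

The same bound with $2v$ in place of $v$ gives uniform integrability on the left of \eqref{product}. Letting $n\to\infty$ there, we get $\eps^{-p}=E^Q\prod_{j\ge1}f_j(\rho_j)$. Equivalently,
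\[
\eps^{-p}\prod_{1\le j\le1/\eps}g_j(v)^{-1}=E^Q\exp\Bigl(pJ'_\eps+\sum_j\bigl(e_j(\rho_j)-1_{\eps j\le1}e_j(1)\bigr)\Bigr).
\]
The last sum is bounded. It tends to zero in probability, since $\rho_j\to1$ for each fixed $j$. So the right side tends to $K$. By \eqref{Psi}, the left side tends to $g_0(v)/\Psi(v)$.
\end{proof}

Lemmas \ref{far}, \ref{flat} and \ref{near} give $\Theta(v)K=8^pe^{\pi\kappa v}$. Together with Lemma \ref{circle} this is \eqref{Theta}. The proofs of Proposition \ref{constant} and Theorem 1 are complete.\qed

\begin{proof}[Proof of Corollary 1]
In a small fixed polydisc around $v=0$, the error in \eqref{main} is a relative error $O(T^{-c/2})$. Taking logarithms and using Cauchy's formula, we obtain a). We also find that the covariance of $X(iT)$ and $X(jT)$, $i\ne j$, and all joint cumulants of order at least three are bounded. This gives b). For c), put $u=x/\sigma^2$. By Fourier inversion and \eqref{main},
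\begin{align*}
P(N(T)=l)&=\frac12\int_{-1}^1Ee^{(u+iy)(X(T)-\pi\kappa-x)}dy\\
&=\frac12e^{-x^2/(2\sigma^2)}\Bigl(\int_{-1}^1e^{-\sigma^2y^2/2}\Psi(u+iy)\,dy+O(T^{-c})\Bigr).
\end{align*}
It remains to expand $\Psi$ at $u$. The linear term integrates to zero.
\end{proof}

\section{Proof of Theorem 2}

In this section $\eta=0$. We show that $\sup_{[0,T]}X/\log T\to3/\sqrt{2\beta}$ almost surely. The proof for $-X$ is the same. Since the supremum increases with $T$, it is enough to consider $T=2^j$. Put $\gamma=\sqrt{2\beta}$.

By \eqref{real}, $Ee^{\gamma X(\lambda)}\le CT^{3/2}$ for $0\le\lambda\le T$. Take a grid of mesh at most $T^{-1/2}$ in $[0,T]$, with $O(T^{3/2})$ points. The maximum of $X$ over this grid exceeds $(3/\gamma+\eps)\log T$ with probability $O(T^{-\gamma\eps})$. Between neighboring points $N$ is monotone and $\mu$ changes by at most $1$. So the Borel--Cantelli lemma gives the upper bound.

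For the lower bound fix a small $\eps>0$ and an integer $n\ge4/\eps$. Put $R=T^{1-\eps}$, $\ell=n^{-1}\log R$ and $t_i=R^{i/n}$. We split the integral in \eqref{mart} over $[t_1,R]$ into the pieces
\[
A_i(\lambda)=\int_{t_i}^{t_{i+1}}\frac{dW}{\sqrt{\beta t}},\qquad
\tilde A_i(\lambda)=\int_{t_i}^{t_{i+1}}\frac{\Re w\,dW}{\sqrt{\beta t}},\qquad1\le i\le n-1,
\]
where $W$ and $w$ correspond to the energy $\lambda$. By \eqref{osc}, up to $\OO(t_1^{-3/2})$ their brackets are $\ell/\beta$ and $\ell/(2\beta)$, and their mutual brackets vanish. We call $\ell/\beta$ and $\ell/(2\beta)$ the sizes of the pieces. The total size $V$ satisfies $\beta V=\frac32(1-\frac1n)\log R$. Let $\mathcal E_\lambda$ be the event that every piece is at least $\gamma$ times its size.

\begin{lemma}\label{second}
Let $\mathcal G=[x+R,x+2R]\cap R^{-1/2}\mathbb Z$. For large $T$, conditionally on the increments of $B$ on $[x+3R,\infty)$, the event $\bigcup_{\lambda\in\mathcal G}\mathcal E_\lambda$ has probability at least $R^{-2/n}$.
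\end{lemma}

\begin{proof}
All probabilities here are conditional. The bounds \eqref{osc} and \eqref{cross} hold for them with nonrandom constants. Lemma \ref{gauss} and the asymptotics of the Gaussian tail give
\[
P(\mathcal E_\lambda)=e^{-\gamma^2V/2}R^{o(1)}=e^{-\beta V}R^{o(1)}.
\]
So the number $Y$ of points $\lambda\in\mathcal G$ at which $\mathcal E_\lambda$ occurs has $EY=R^{3/(2n)+o(1)}$.

Let $\lambda$ and $\lambda+d$ lie in $\mathcal G$, with $d>0$. Among the pieces at $\lambda$ we keep the $A_i$ with $t_{i+1}\le d$ and the $\tilde A_i$ with $t_i\ge d^{-2}$. Let $V_d$ be their total size. Counting these pieces separately for $d\ge1$ and $d<1$, we find
\[
\beta V_d\ge\log(d\sqrt R)-3\ell .
\]
The mutual bracket of a kept piece with any piece at $\lambda+d$ is $\OO(1)$. For $A_i$ this follows from $\int_0^d(t(t+d))^{-1/2}dt\le2$, and for $\tilde A_i$ it follows from \eqref{cross}.

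Let $M$ be the sum of the kept pieces and of all pieces at $\lambda+d$. Then $\langle M\rangle=V+V_d+\OO(1)$. Outside a negligible event this is at most $V+V_d+(\log R)^{3/4}$. On $\mathcal E_\lambda\cap\mathcal E_{\lambda+d}$ we have $M\ge\gamma(V+V_d)$. Since $E\exp(\gamma M-\gamma^2\langle M\rangle/2)=1$,
\[
P(\mathcal E_\lambda\cap\mathcal E_{\lambda+d})\le e^{-\beta(V+V_d)}R^{o(1)}\le e^{-\beta V}\,\frac{R^{3/n+o(1)}}{d\sqrt R}.
\]
Here $d\sqrt R$ runs over positive integers not exceeding $R^{3/2}$. Summing, we get $EY^2\le R^{9/(2n)+o(1)}$. Hence $P(Y>0)\ge(EY)^2/EY^2\ge R^{-3/(2n)-o(1)}$.
\end{proof}

The event in Lemma \ref{second} depends only on the increments of $B$ on $[x,\infty)$. We apply the lemma successively to the points $x\in3R\mathbb Z\cap[0,T-2R]$, in decreasing order. There are about $T^\eps/3$ of them, and $R^{-2/n}\ge T^{-\eps/2}$. So, with probability at least $1-\exp(-cT^{\eps/2})$, there is $\lambda\in[R,T]\cap R^{-1/2}\mathbb Z$ such that
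\[
\sum_i\bigl(A_i(\lambda)+\tilde A_i(\lambda)\bigr)\ge\gamma V=\frac3\gamma\Bigl(1-\frac1n\Bigr)(1-\eps)\log T .
\]
By \eqref{mart}, $X(\lambda)$ differs from this sum by $\theta(t_1)+(\theta(\lambda)-\theta(R))+\OO(1)$. Both $t_1$ and $\lambda/R$ are at most $T^\eps$. So \eqref{real} with $v=\pm\eps^{-1/2}$ shows that, for each fixed $\lambda$, this difference exceeds $C\sqrt\eps\log T$ in absolute value with probability $O(T^{-3})$. Here $C$ depends only on $\beta$. A union bound over the at most $T^{3/2}$ grid points and the Borel--Cantelli lemma give
\[
\liminf_{T\to\infty}\frac{\sup_{[0,T]}X}{\log T}\ge\frac3\gamma-C\sqrt\eps\qquad\text{almost surely}.
\]
Letting $\eps\to0$, we obtain the first statement of the theorem.

It implies that $\limsup_{\lambda\to\infty}\pm X(\lambda)/\log\lambda=3/\gamma$. The function $X$ decreases between eigenvalues and jumps by $\pi$ at each of them, so the upper limit may be taken along $\lambda=\Lambda_j$. There $X=\pi j-\mu(\Lambda_j)$ and $\log\Lambda_j\sim\frac23\log j$. This gives the second statement.\qed

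\end{document}
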